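# The transverse invariant in link Floer homology under arbitrary symplectic and Lagrangian cobordisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cavallo proved that a Legendrian isotopy of links in a rational homology sphere gives a map on collapsed link Floer homology preserving the invariant 𝔏. We prove that a map preserving the invariant exists for every symplectic cobordism between null-homologous transverse links, in every Liouville cobordism. The same holds for oriented Lagrangian cobordisms without caps or closed components. In particular, the GRID invariants of knots obstruct all oriented Lagrangian cobordisms, decomposable or not. We also prove Cavallo's conjecture that his invariant is the BRAID invariant.

## 1. Introduction

Let R = 𝔽[U], where 𝔽 = ℤ/2. We call an oriented link *null-homologous* if its total integral homology class vanishes. Its components need not be null-homologous.

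For a null-homologous transverse link T in a closed connected contact 3-manifold (Y,ξ), write

$$\mathfrak t(T)\in M(T):=cHFL^-(-Y,T)$$

for the BRAID invariant of Baldwin, Vela-Vick and Vértesi [BVV], with the variables of all components set equal to U. Setting U = 0 gives the hat invariant $\hat{\mathfrak t}(T)$. For a Legendrian link we use its positive transverse push-off. For knots, 𝔱 is the invariant of Lisca, Ozsváth, Stipsicz and Szabó [LOSS].

A *Liouville cobordism* from (Y₋,ξ₋) to (Y₊,ξ₊) is a compact 4-manifold W with a 1-form λ such that dλ is symplectic, the Liouville field Z points inward along Y₋ and outward along Y₊, and ξ± = ker(λ|Y±).

A *symplectic* or *Lagrangian cobordism* from T₋ to T₊ is a compact, oriented, properly embedded surface of that type, with boundary T₊ − T₋, which is tangent to Z near ∂W. Symplectic surfaces are oriented by dλ.

### Previous results

Cavallo [C, Theorem 1.2] defined an invariant 𝔏 of Legendrian links with null-homologous components in rational homology spheres. He showed that Legendrian *isotopy* gives a chain map preserving it. The strongest results I know for *cobordisms* are the following.

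- Baldwin and Sivek [BS2, BS3] treat the hat invariant under Lagrangian concordances of knots in symplectizations.
- Golla and Juhász [GJ] treat regular Lagrangian concordances in Weinstein cobordisms.
- Baldwin, Lidman and Wong [BLW] treat decomposable Lagrangian cobordisms of any genus in ℝ×ℝ³; see [JPSWW] for a refinement. Tovstopyat-Nelip [TN] treats decomposable cobordisms in Weinstein cobordisms.
- Juhász, Miller and Zemke [JMZ, Theorem 1.2] treat the hat and minus invariants under ascending surfaces with positive critical points in Weinstein cobordisms.

In positive genus, all of these require a compatible handle structure on both W and the surface. This is a real restriction: there are non-regular Lagrangian concordances [DG], and non-decomposable Lagrangian cobordisms of every positive genus [GK].

### New results

**Theorem A.** *Let (W,λ) be a Liouville cobordism between closed connected contact 3-manifolds, and let T± ⊂ Y± be nonempty null-homologous links. Suppose that either*

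1. *T± are transverse and W contains a symplectic cobordism from T₋ to T₊; or*
2. *T± are Legendrian and W contains a Lagrangian cobordism from T₋ to T₊, not necessarily exact, each component of which meets Y₊.*

*Then there is a homogeneous R-linear map*

$$F:M(T_+)\to M(T_-)\qquad\text{with}\qquad F(\mathfrak t(T_+))=\mathfrak t(T_-).$$

*For any defining diagrams with one pair of basepoints per component, F is induced by a chain map sending the distinguished generator to the distinguished generator.*

There is no hypothesis on the genus or on handle decompositions, and W need not be Weinstein.

**Corollary B.**

(a) *In Theorem A, Uᵏ𝔱(T₊) ∈ UᵐM(T₊) implies Uᵏ𝔱(T₋) ∈ UᵐM(T₋). Likewise Uᵏ𝔱(T₊) = 0 implies Uᵏ𝔱(T₋) = 0, and $\hat{\mathfrak t}(T_+)=0$ implies $\hat{\mathfrak t}(T_-)=0$.*

(b) *Suppose a null-homologous transverse (or Legendrian) link T bounds a symplectic (or oriented Lagrangian) surface in a Liouville filling, cylindrical near the boundary. Then 𝔱(T) generates a free summand of M(T), and $\hat{\mathfrak t}(T)\ne0$.*

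(c) *Let Λ± be Legendrian knots in standard ℝ³. If one of the GRID invariants $\hat\lambda^+,\hat\lambda^-$ vanishes for Λ₊ but not for Λ₋, then there is no Lagrangian cobordism from Λ₋ to Λ₊ in the symplectization.*

For knots, (c) removes the word "decomposable" from [BLW, Theorem 1.2]. The examples of [BLW, Theorem 1.6] show that in every genus it excludes cobordisms allowed by smooth topology and the classical invariants.

The next result proves [C, Conjecture 1.3]. It shows that Theorem A extends Cavallo's theorem from isotopies to cobordisms.

**Theorem C.** *Whenever Cavallo's invariant 𝔏(L) is defined, an isomorphism of graded R-modules takes it to 𝔱(L).*

Theorem A is an existence statement, as is Cavallo's theorem. I do not claim that F is canonical, or that it equals the link cobordism map used in [JMZ].

The proof has three steps.

1. We absorb the topology of the surface into the page of an open book, so that only a concordance remains.
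2. Across this concordance, monopole Floer homology shows that vanishing of 𝔱 passes from the positive end to the negative end.
3. Connected sums with suitable knots in overtwisted spheres turn this vanishing statement into a module map.

## 2. Results used

**(F1)** Every transverse link is a sublink of the binding of a supporting open book [BEV, Ch]. By first adding an unknot to the link, we can make it a proper sublink.

**(F2)** The pair (M(T), 𝔱(T)) is a transverse invariant up to isomorphism. For knots it is the LOSS invariant of any Legendrian approximation [BVV].

The isomorphisms in [BVV] come from quasi-isomorphisms of free complexes over polynomial rings, so they survive collapsing the variables. Variables on the same component are chain homotopic, so it does not matter which one is used.

**(F3)** For Legendrian knots, positive stabilization multiplies 𝔱 by U. If the contact invariant of ξ is nonzero, for instance if ξ is Stein fillable, then 𝔱 is not torsion [LOSS].

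**(F4)** If K is the connected binding of a supporting open book of genus g, then 𝔱(K) ≠ 0 [V]. It lies in Alexander grading (sl(K)+1)/2 = g, measured with respect to the page [OS]. This is the top Alexander grading of M(K).

**(F5)** Let L be a null-homologous Legendrian knot. Let Xⱼ be the complement of a standard neighbourhood of its j-fold negative stabilization. Then M(L) is the direct limit of the sutured Floer groups SFH(−Xⱼ), and 𝔱(L) is the limit of the contact classes EH(Xⱼ) [EVZ]. In particular, 𝔱(L) = 0 if and only if EH(Xⱼ) = 0 for some j.

**(F6)** A connected contact manifold X with convex boundary has a *contact closure* X ∪ Q, with a curve η ⊂ Q [BS1]. The contact piece Q and the curve η are constructed using only the contact structure near ∂X. We take the closure of sufficiently large genus. Then EH(X) = 0 if and only if the monopole contact class of X ∪ Q vanishes with Novikov local coefficients Γ_η in characteristic two [BS3, Main Theorem].

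**(F7)** Given a Liouville cobordism and a 2-chain in it with boundary η₊ − η₋, the induced monopole map sends the contact class of Y₊, with coefficients given by η₊, to a unit multiple of that of Y₋, with coefficients given by η₋. This is due to Hutchings and Taubes [HT]; see [BS1, §2] for this formulation.

In Lemma 7 we also use the cabling formula of Hanselman and Watson, which is recalled there.

## 3. Diagrams for binding components

A *marked open book* is a triple P = (S,φ,T). Here S is a compact oriented surface, φ is a diffeomorphism equal to the identity near ∂S, and T = B₁ ∪ … ∪ Bₙ is a union of boundary circles meeting every component of S. We allow S to be disconnected. We regard T as a transverse link in the supported contact manifold.

On ℂ we use the polar angle θ and the function ρ = |z|²/2. Near a binding component, the Thurston–Winkelnkemper contact form can be taken to be

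$$f(\rho)\,d\tau+\rho\,d\theta,\qquad f>0,\quad f'<0. \tag{1}$$

Here τ is an angular coordinate on the binding and θ is the fibration.

The curve {ρ = ε, θ = τ} is a transverse one-strand braid. Letting ε → 0 gives a transverse isotopy from it to the binding component. Thus T is represented by a braid with one marked point pᵢ near each Bᵢ. Its pointed monodromy is φψ, where ψ pushes each pᵢ once, in the positive direction, around a circle parallel to Bᵢ.

We describe the BRAID diagram of this braid. Choose disjoint arcs aⱼ cutting S into n discs, each containing one pᵢ. Form the Honda–Kazez–Matić diagram [HKM] on Σ = S_{1/2} ∪ −S₀, with

$$\alpha_j=a_j\cup a_j,\qquad \beta_j=b_j\cup\varphi(b_j).$$

Here bⱼ is the usual push-off of aⱼ, meeting it once, at xⱼ ∈ S_{1/2}. Put zᵢ at pᵢ ∈ S_{1/2} and wᵢ at pᵢ ∈ S₀. Then drag wᵢ around the circle parallel to Bᵢ, crossing the α-curves and pushing the β-curves ahead of it. We may stop anywhere after the last α-strand.

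Let C(P) be the Floer complex of (Σ,β,α) that counts discs with n_z = 0, weighted by $U^{n_w}$. The generator **x** = {xⱼ} represents a class 𝔱(P). For connected S this is 𝔱(T).

Every region of S_{1/2}, apart from the thin triangles between aⱼ and bⱼ, contains a point zᵢ. As in [HKM], this has two consequences:

- the diagram is weakly admissible;
- the only nonnegative domain starting at **x** with n_z = 0 is the constant one.

Hence isotopies of the β-curves supported in S₀ and avoiding the basepoints induce homotopy equivalences fixing **x**.

For a disjoint union, C(P₁ ⊔ P₂) = C(P₁) ⊗_R C(P₂). Since R is a principal ideal domain, the Künneth map is injective. Therefore

$$\mathfrak t(P_1\sqcup P_2)=0\iff \mathfrak t(P_1)\otimes\mathfrak t(P_2)=0\ \text{ in }\ H_*C(P_1)\otimes_R H_*C(P_2). \tag{2}$$

### Proof of Theorem C

We follow the strategy used for knots in [BVV, §5], and find one diagram that computes both invariants.

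Let T be the push-off of L. By (F1), represent T by a marked open book with an unmarked boundary circle B₀. Choose the Liouville form on the page to be s dτ, with −δ ≤ s ≤ 1, on a collar of each Bᵢ, i ≥ 1. Stokes' theorem permits this because B₀ can be made as long as we like.

The circles s = 0 in one page form a Legendrian link L′ whose components are homologically independent in the page. The circles s = const > 0, continued along the page to the binding, give a transverse isotopy from the push-off of L′ to T. So 𝔏(L) and 𝔏(L′) are isomorphic, by [C, Theorem 6.2].

Choose the arcs as follows:

- for 1 ≤ i ≤ n, an arc aᵢ from Bᵢ to B₀;
- for 2 ≤ i ≤ n, an arc with ends on B₀ cutting off an annular neighbourhood of aᵢ ∪ Bᵢ;
- further arcs, disjoint from the collars of T, cutting the rest of S into a disc.

This system is adapted to L′ in the sense of [C, §2.1], with distinguished arcs a₁, …, aₙ.

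In the BRAID diagram above, wᵢ crosses only αᵢ. We can therefore stop it in the thin strip between αᵢ and βᵢ, without moving any β-curve. Slide it within that strip into S_{1/2}. The result is Cavallo's diagram for L′, oriented as T, and **x** is his distinguished generator. ∎

## 4. Joining binding components

The following operation is the knotification of Ozsváth and Szabó [OSz], performed on the page.

**Lemma 1.** *Let B₁ ≠ B₂ be marked circles of P. Form P′ by attaching an oriented 1-handle to the page with one foot on each, extending φ by the identity, and marking the merged circle. Then 𝔱(P) = 0 if and only if 𝔱(P′) = 0.*

*Proof.* Attach the handle next to p₁ and p₂. It joins two of the discs cut out by the arcs, so the same arcs serve for P′.

The new Heegaard surface Σ′ is Σ with a tube joining the regions of z₁ and z₂. The discs we count avoid these regions. So the diagram of P, drawn on Σ′, still computes C(P).

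The circle parallel to the merged boundary is a concatenation ℓ₁ℓ₂. Here ℓᵢ runs along Bᵢ and has its endpoints on the tube. In the diagram of P, the point wᵢ has been dragged almost to the end of ℓᵢ. All β-strands crossing ℓᵢ lie ahead of it, and all α-strands lie behind it.

Place a new point q next to w₁, and leave w₁ where it is. Drag q through the tube and along ℓ₂ until it is next to w₂, pushing the β-strands ahead of it in a thin finger. The finger passes through the tube once. The resulting curves define two complexes with the same generators, both counting discs with n_z = 0:

- C_w uses the exponent $n_{w_1}+n_{w_2}+\sum_{i\ge3}n_{w_i}$;
- C_q uses the exponent $n_q+\sum_{i\ge3}n_{w_i}$.

The finger move crosses no wᵢ or zᵢ. So C_w is homotopy equivalent to C(P), by a map fixing **x**. On the other hand, q has been dragged along all of ℓ₁ℓ₂, so C_q = C(P′).

For a generator **y**, let N(**y**) be the number of its coordinates at intersection points created by the finger.

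*Every domain preserves N.* Let δ be the belt circle of the tube. It misses the α-curves, and it meets the β-curves only in the finger. It cuts off the tips of the strands of the finger. These tips are arcs which all leave δ on the same side, and the intersection points on them are exactly the new ones.

Let D be a domain from **y** to **y**′. The β-part of ∂D has boundary ±(**y** − **y**′). Counting its endpoints on the tips gives

$$\delta\cdot\partial D=\pm\big(N(\mathbf y)-N(\mathbf y')\big).$$

The left side vanishes, since ∂D is null-homologous in Σ′.

Consequently the generators with N = 0 span direct summands C_w⁰ ⊂ C_w and C_q⁰ ⊂ C_q. Both contain **x**.

*These summands are equal.* Let D connect two generators with N = 0, and suppose n_z(D) = 0. Then D has no corner at a new intersection point. So its jump in multiplicity across each α-strand met by the finger is the same in the middle of the finger as just outside it.

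Along the middle of the finger, these jumps add up to $n_q(D)-n_{w_1}(D)$. A parallel path just outside the finger starts on the tube, in the region of z₁, and ends at w₂. Along it the jumps add up to $n_{w_2}(D)$. Hence

$$n_q(D)=n_{w_1}(D)+n_{w_2}(D).$$

Thus C_w⁰ = C_q⁰. So **x** is a boundary in C_w exactly when it is a boundary in C_q. ∎

## 5. From cobordisms to concordances

Let P = (S,φ,T) be a marked open book. Let G be a compact oriented surface with ∂G = ∂₊G − T, such that every component of G meets ∂₊G. Define

$$P\cup G=(S\cup_T G,\ \varphi\cup\mathrm{id},\ \partial_+G).$$

The first lemma is the standard attachment of 1-handles along the binding.

**Lemma 2.** *There is a Liouville cobordism from the manifold of P to that of P ∪ G which contains a symplectic cobordism, diffeomorphic to G, between the marked links.*

*Proof.* Let S⁺ be S ∪ G with collars added to the unmarked boundary circles. Let E ⊂ S⁺ consist of S⁺ ∖ S together with a collar of ∂S in S on which φ is the identity. By Stokes' theorem there is a 1-form μ on S⁺ with dμ > 0 which is positive on ∂S and on ∂S⁺.

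Let V ⊂ V⁺ be the mapping tori of S and S⁺, fibred by θ. The Thurston–Winkelnkemper construction gives a 1-form σ on V⁺, equal to μ over E, with dσ > 0 on the fibres. Choose K > 0 so that σ + ρ dθ is contact for every constant ρ ≥ K.

Then λ = σ + ρ dθ is a Liouville form on V⁺ × {ρ > 0}. It extends smoothly over E × ℂ, where its Liouville field is Z_μ + ρ∂_ρ. Consider the two hypersurfaces

$$(V\times\{K+1\})\cup(\partial S\times\{\rho\le K+1\}),\qquad (V^+\times\{K+2\})\cup(\partial S^+\times\{\rho\le K+2\}).$$

After rounding corners, both are transverse to the Liouville field. They are the Thurston–Winkelnkemper contact manifolds of P and P ∪ G. The region between them contains the symplectic surface G × {0}, which is tangent to the Liouville field. ∎

The next proposition is a converse: every symplectic cobordism is one of this standard kind followed by a concordance.

**Proposition 3.** *Let C be a symplectic cobordism from T₋ to T₊ in a Liouville cobordism (W,λ), where Y₋ may be disconnected. Let P be a marked open book for (Y₋,T₋). Then there is a Liouville cobordism from the manifold of P ∪ C to Y₊ whose Liouville flow carries the marked link onto T₊.*

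*Proof.* By Stokes' theorem every component of C meets Y₊, so P ∪ C is defined. Attach a piece of the negative symplectization to W and rescale. We may then assume that λ|Y₋ is a Thurston–Winkelnkemper form for P, given by (1) near T₋.

*Step 1: a normal form near C.* Extend C by short cylinders into the completion of W, obtaining Ĉ. Put μ = λ|Ĉ.

A transverse knot has a standard neighbourhood with any prescribed framing. Passing to the symplectization gives coordinates near each end of Ĉ in which

$$\lambda=s\,d\tau+\rho\,d\theta,\qquad Z=s\partial_s+\rho\partial_\rho,\qquad \hat C=\{\rho=0\}. \tag{3}$$

At the negative ends we use the coordinates determined by (1), so that Y₋ = {s = f(ρ)}. They trivialize the symplectic normal bundle of Ĉ there. This trivialization extends over Ĉ, because every component has a positive end. At the positive ends we choose coordinates (3) with the resulting framings.

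The symplectic neighbourhood theorem, relative to the ends, identifies a neighbourhood of Ĉ with Ĉ × {ρ < ε₀}, carrying the symplectic form d(μ + ρ dθ).

The form λ − μ − ρ dθ is closed, pulls back to zero on Ĉ, and vanishes over a neighbourhood of the ends. Integration along radii writes it as dH, with H = 0 over that neighbourhood. Replace λ by λ − d(χ(ρ)H), where χ is a cutoff equal to 1 near 0. This changes λ only in the interior of W. After shrinking ε₀ we have

$$\lambda=\mu+\rho\,d\theta\quad\text{on }\hat C\times\{\rho<\varepsilon_0\}.$$

*Step 2: a new negative boundary.* Take ε > 0 small. Let C° ⊂ Ĉ be the subsurface bounded by the circles s = f(2ε) at the negative ends, and by circles T′ lying slightly below T₊ in the charts (3).

Choose a smooth function u: C° → [0,2ε] with these properties:

- near the negative ends, u is a nonincreasing function of s which smooths max(f⁻¹(s), ε) from above, and equals f⁻¹(s) near s = f(2ε);
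- away from the ends, u = ε;
- near T′, u is a nonincreasing function of s which vanishes exactly on T′, with du/ds < 0 there.

Set

$$Y'=(Y_-\setminus\{\rho<2\varepsilon\})\ \cup\ \{\rho=u\}.$$

This is a smooth closed hypersurface in W, disjoint from Y₊. It is smooth along T′ because there s is a smooth function of ρ.

On the graph of u we have Z(ρ − u) = u − s·du/ds > 0, where the derivative term is absent away from the ends. Remove from W the region between Y₋ and Y′. What remains is a Liouville cobordism W′ from Y′ to Y₊. By (3), its Liouville flow carries T′ onto T₊.

*Step 3: the open book on Y′.* On the graph of u the contact form is μ + u dθ. The function θ extends the fibration of P over the graph, away from T′.

The new part of each page is a copy of C°, on which dλ restricts to dμ > 0. The contact form is positive on T′. The flow of ∂_θ shows that the monodromy on C° is the identity. Hence the contact structure on Y′ is supported by P ∪ C, with marked link T′. ∎

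The next proof uses the closure technique of Baldwin and Sivek [BS2], applied to each term of the limit in (F5).

**Proposition 4.** *Let W be a Liouville cobordism between closed connected contact manifolds. Suppose its Liouville flow carries a null-homologous transverse knot K₋ onto a null-homologous transverse knot K₊. If 𝔱(K₊) = 0, then 𝔱(K₋) = 0.*

*Proof.* The flow gives a contactomorphism from a neighbourhood V₋ of K₋ to a neighbourhood V₊ of K₊. Let a: V₋ → (0,∞) be the flow time, and put λ₋ = λ|Y₋. The flow lines sweep out the region

$$\{(t,y): y\in V_-,\ 0\le t\le a(y)\},\qquad\text{on which }\lambda=e^t\lambda_-.$$

Choose a Legendrian approximation of K₋ inside V₋. Choose its negative stabilizations, and their standard neighbourhoods, inside V₋ as well. Transport all of them to V₊.

By (F5), one of these standard neighbourhoods, N₋ ⊂ V₋, has an image N₊ ⊂ V₊ with EH(X₊) = 0, where X± = Y± ∖ int N±.

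The flow identifies the contact structures near ∂X₋ and ∂X₊. So the same piece Q, with the same curve η, gives contact closures of both. Extend λ₋|X₋ to a contact form λ_Q over Q. Extend the function a from V₋ ∩ X₋ to a positive function over Q.

Remove from W the flow lines through int N₋, and glue in

$$\big(\{(t,y):y\in Q,\ 0\le t\le a(y)\},\ e^t\lambda_Q\big).$$

The result is a Liouville cobordism from X₋ ∪ Q to X₊ ∪ Q. The flow lines through η form an annulus joining its two copies.

By (F6), the twisted monopole contact class of the positive end vanishes. By (F7), so does that of the negative end. Then (F6) gives EH(X₋) = 0, and (F5) gives 𝔱(K₋) = 0. ∎

We also need the following known perturbation; compare [CGHS].

**Lemma 5.** *A Lagrangian cobordism Λ, each component of which meets Y₊, can be perturbed to a symplectic cobordism between the positive transverse push-offs of its ends.*

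*Proof.* Near each end, choose coordinates with λ = eᵗ(dz − y dτ) and Λ = {y = z = 0}.

There is a 1-form γ on Λ with dγ > 0 which equals c·eᵗdτ near each end, for constants c > 0. Indeed, by Stokes' theorem it suffices to take the constants at the positive ends large.

Choose a vector field X such that ι_X dλ restricts to γ on Λ, and X = −c∂_y near the ends. Let Λ_ε be the image of Λ under its time-ε flow. The form dλ pulls back from Λ_ε to ε dγ + O(ε²), which is positive for small ε > 0. The ends of Λ_ε are cylinders over the curves {z = 0, y = −εc}, which are the positive push-offs. ∎

## 6. Detecting module maps by vanishing

For null-homologous T, each Spinᶜ summand of M(T) has a relative Alexander ℤ-grading in which U has degree −1. So M(T) is a finite direct sum of homogeneous cyclic modules R/Uⁿ with 1 ≤ n ≤ ∞, where R/U^∞ means R.

The following lemma is a form of the classical criterion by Ulm sequences, due to Kaplansky.

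**Lemma 6.** *Let M and M′ be finitely generated graded R-modules, with homogeneous elements x ∈ M and y ∈ M′. Suppose that for all 0 ≤ k < m,*

$$U^kx\in U^mM\ \Longrightarrow\ U^ky\in U^mM'.$$

*Then some homogeneous R-linear map M → M′ sends x to y.*

*Proof.* The hypothesis passes to each cyclic summand of M′. So we may assume that M′ = R/Uⁿ, with generator e′, and that y = Uᵃe′ with a < n.

Decompose M into cyclic summands with homogeneous generators eᵢ of orders nᵢ. Write $x=\sum_{i\in I}U^{k_i}e_i$, with kᵢ < nᵢ.

If n < ∞, take k = n − a − 1 and m = n. Then Uᵏy ∉ UᵐM′, so Uᵏx ∉ UᵐM. Hence some i ∈ I satisfies kᵢ + k < min(nᵢ, n). This says that kᵢ ≤ a and nᵢ + a − kᵢ ≥ n.

If n = ∞, take k larger than every finite nᵢ, and m = a + k + 1. The same argument gives i ∈ I with nᵢ = ∞ and kᵢ ≤ a.

In both cases, send eᵢ to $U^{a-k_i}e'$ and the other generators to 0. This map is well defined and sends x to y. Its degree is deg y − deg x. ∎

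Each of the conditions in Lemma 6 can be tested by a knot.

**Lemma 7.** *For all 0 ≤ k < m there is a transverse knot J, in some contact structure on S³, such that 𝔱(J) = Uᵏe, where e generates a direct summand R/Uᵐ of M(J).*

*Proof.* Let Eₘ be the (m,1)-cable of the figure-eight knot. It is fibred of genus m. We claim that, for either Eₘ or its mirror, HFK⁻ has a summand R/Uᵐ generated in Alexander grading m.

We use the immersed curve invariant [HRW, §4], drawn with pegs at half-integer heights on a vertical line.

- Its intersections with the line are the generators of $\widehat{HFK}$, and height is Alexander grading.
- The arcs on one fixed side of the line correspond to the torsion summands of HFK⁻. An arc from height a − ℓ to height a gives R/U^ℓ, generated in grading a.
- Mirroring the knot exchanges the two sides.

By [HW, Theorem 1], the curve of the (m,1)-cable is obtained as follows. Draw m copies of the companion's curve side by side, with their pegs. Stretch each vertically by the factor m, and place each one unit lower than the previous one. Then slide the pegs horizontally onto one line, carrying the curve along.

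The curve of the figure-eight knot has a figure-eight shaped component around the pegs at heights ±1/2. After cabling, the leftmost copy of this component encloses the pegs at heights m − 1/2 and −1/2. It passes to the left of all pegs between them. So it consists of four arcs:

- right arcs joining the heights (m, m−1) and (0, −1);
- left arcs joining the heights (m, 0) and (m−1, −1).

The left arc from height 0 to height m proves the claim.

Choose the mirror so that the summand occurs in HFK⁻(−S³,K). Regard K as the transverse binding of its open book. Since K is fibred, M(K) has dimension one in Alexander grading m. By (F4), 𝔱(K) is therefore the generator e of the summand.

Now positively stabilize a Legendrian approximation of K exactly k times, and let J be its push-off. By (F3), 𝔱(J) = Uᵏe. ∎

For this J, any R-module M and any x ∈ M, we have

$$x\otimes\mathfrak t(J)=0\ \text{ in }M\otimes_RM(J)\iff U^kx\in U^mM. \tag{4}$$

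**Lemma 8.** *For g ≥ 1, let Π_g be the marked open book of genus g with one boundary circle and identity monodromy. Then 𝔱(Π_g) generates a free direct summand of its module.*

*Proof.* The supported contact structure is Stein fillable, so the class is not torsion, by (F3). By (F4) it lies in the top Alexander grading. In a decomposition into homogeneous cyclic modules, it is therefore a sum of generators. At least one of these generates a free summand. Projection onto that summand sends the class to 1 ∈ R. ∎

## 7. Proofs of the main results

### Proof of Theorem A

By Lemma 5 it suffices to treat a symplectic cobordism C ⊂ W. We verify the hypothesis of Lemma 6. Fix 0 ≤ k < m and suppose that

$$U^k\mathfrak t(T_+)\in U^mM(T_+).$$

Let J be the knot of Lemma 7. By (F1), choose marked open books P₊, P₋ and P_J for T₊, T₋ and J. By (2) and (4),

$$\mathfrak t(P_+\sqcup P_J)=0.$$

*Making the positive end a knot.* Let G be a connected planar cobordism from the marked circles of P₊ ⊔ P_J to one circle. The open book (P₊ ⊔ P_J) ∪ G is obtained by repeating the operation of Lemma 1. Its marked link is a knot K₊, and Lemma 1 gives 𝔱(K₊) = 0.

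Take the disjoint union of (W,C) with a piece of symplectization containing the trivial cylinder over J. Stack the cobordism of Lemma 2 for G on top. The contact forms can be matched by rescaling and inserting a piece of symplectization.

This gives a symplectic cobordism C′ from T₋ ⊔ J to K₊ in a Liouville cobordism. The surface C′ is connected, because G is connected and every component of C meets Y₊. Let g be its genus.

*Passing to the negative end.* Let K₋ be the marked knot of (P₋ ⊔ P_J) ∪ C′. Its ambient manifold is connected.

Both K₊ and K₋ are null-homologous. Indeed, K± is homologous within its page to T± + J, and its ambient manifold is a connected sum of Y±, S³ and copies of S¹×S².

Proposition 3, applied to C′, gives a Liouville cobordism whose flow carries K₋ onto K₊. By Proposition 4,

$$\mathfrak t(K_-)=0.$$

*Removing the added topology.* By the classification of surfaces, (P₋ ⊔ P_J) ∪ C′ is obtained from P₋ ⊔ P_J ⊔ Π_g by repeating the operation of Lemma 1 until one marked circle remains. If g = 0, omit Π_g. Hence

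$$\mathfrak t(P_-\sqcup P_J\sqcup\Pi_g)=0.$$

By (2) and Lemma 8, 𝔱(T₋) ⊗ 𝔱(J) = 0. By (4),

$$U^k\mathfrak t(T_-)\in U^mM(T_-).$$

Lemma 6 now gives the map F.

*The chain map.* Let C± be the complexes of the given diagrams, with distinguished generators **x**±. Since R is a principal ideal domain, C₊ is a direct sum of pieces of two kinds: Re with ∂e = 0, and Re′ ⊕ Re with ∂e′ = re for some r ≠ 0.

Send each e to a cycle representing F[e]. Send each e′ to a chain whose boundary is r times that cycle. This defines a chain map f inducing F, so f(**x**₊) = **x**₋ + ∂b for some chain b.

Define an R-linear map h by h(**x**₊) = b and h = 0 on the other generators of the diagram. Then f + ∂h + h∂ induces F and sends **x**₊ to **x**₋. ∎

### Proof of Corollary B

(a) The first two statements follow from the R-linearity of F. For the third, set U = 0 in the chain map.

(b) Discard closed components. By Lemma 5 we may assume that the surface is symplectic. Choose a Darboux chart at one of its interior points in which it is a complex line. Add an exact form to λ so that the Liouville field is radial near that point, and remove a small round ball.

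We obtain a symplectic cobordism to T from the standard transverse unknot, whose invariant is 1 ∈ R. Theorem A gives a map M(T) → R sending 𝔱(T) to 1, so 𝔱(T) generates a free summand. Part (a) gives $\hat{\mathfrak t}(T)\neq0$.

(c) By [BVV], $\hat\lambda^\pm(\Lambda)$ corresponds to $\hat{\mathfrak t}(\pm\Lambda)$; see [BLW, §1.1]. Reversing orientations if necessary, we have $\hat{\mathfrak t}(\Lambda_+)=0$ and $\hat{\mathfrak t}(\Lambda_-)\ne0$.

Suppose a cobordism exists. View it in the symplectization of S³, and consider its component containing Λ₊. If this component also contains Λ₋, it contradicts (a). Otherwise it is a Lagrangian filling of Λ₊ in the 4-ball, which contradicts (b). ∎
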